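# Solitons in a harmonic trap as point vortices: regular triplets and chaotic quadruplets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bright solitons held in a parabolic potential collide again and again, both in recirculating fiber loops and in Bose-Einstein condensates. Their motion is usually described by classical particles with a fitted pair potential, a model that has no error estimate and fails for simultaneous collisions. Here, we derive the collective motion from the wave equation itself. In a trap of small frequency $\omega$, any number of solitons move in the position-velocity plane like point vortices whose swirl velocity is set by the collision shift. We prove this over a number of collisions of order $\omega^{-1}\ln(1/\omega)$, allowing equal amplitudes, arbitrary phases and multiple collisions. The vortex motion is integrable for three solitons. For four identical solitons we prove that it is chaotic, and that the wave equation follows the chaotic orbits. In a weak trap, chaos at leading order therefore starts with four solitons.

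## I. Introduction

Solitons of the one-dimensional nonlinear Schrödinger (NLS) equation emerge from a collision with only a shift of position and phase [1]. A trapping potential breaks this integrable structure and makes the same solitons meet repeatedly, so that the shifts accumulate. The effect was measured with matter waves [2]. More recently, Copie, Suret and Randoux [3] created programmable traps in a recirculating fiber loop and recorded pairs and triplets of optical solitons over many collisions.

These observations are interpreted with a model of particles interacting through a $\mathrm{sech}^2$ potential [4,5]. It gives the frequency shift of a pair [6] and predicts chaos from three solitons onwards [5]. However, the potential is fitted to the two-body shift, and the model fails when three solitons overlap, as they do in the irregular experiment of Ref. [3]. Rigorous results cover one soliton in a slowly varying potential [7], a collision of two fast solitons [8], and two solitons of the modified Korteweg-de Vries equation [9]. They do not reach repeated collisions. For $N$ solitons, a reduction to the multisoliton manifold has been tested numerically [10].

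Classical particles suggest a different picture. Averaging over the trap oscillation turns a short-range force into a long-range interaction in phase space [11]. Simulations of trapped hard rods also find regular motion for three rods and chaos for four [12].

In this work, we establish such a picture for the wave equation, with an error bound, and we determine the number of solitons at which the averaged motion becomes chaotic. We know of no earlier derivation from the wave equation of the long-time collective motion of three or more trapped solitons. The results are analytical, and the proofs are given in the Supplement.

## II. Setup and models

We consider the lossless Gross-Pitaevskii (GP) equation

$$i\psi_t=-\tfrac12\psi_{xx}-|\psi|^2\psi+V\psi,\qquad V=\tfrac12\omega^2x^2 .\tag{1}$$

In a fiber loop, $x$ is the retarded time and $t$ is the distance in units of the nonlinear length $L_{\rm NL}$. A trap of spatial period $Z_0$ has $\omega=2\pi L_{\rm NL}/Z_0$. A soliton of amplitude $a$, velocity $v$, position $Y$ and phase $\theta$ has the profile

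$$S_{a,v,Y,\theta}(x)=a\,\mathrm{sech}[a(x-Y)]\,e^{i[v(x-Y)+\theta]} .\tag{2}$$

Without a trap, a soliton of amplitude $A_j$ that crosses one of amplitude $A_k$ at relative speed $r$ advances by [1]

$$\Delta_{jk}(r)=\frac1{A_j}\ln\frac{(A_j+A_k)^2+r^2}{(A_j-A_k)^2+r^2}.\tag{3}$$

We attach to each soliton the point $z_j=\omega Y_j+iv_j$. In the absence of interactions, all these points rotate as $e^{-i\omega t}$. Two solitons meet when $z_j-z_k$ is vertical, which happens twice per period, and their relative speed is then $|z_j-z_k|$. Each meeting displaces $z_j$ by $\omega\Delta_{jk}$ at right angles to $z_j-z_k$. This suggests writing $z_j\approx e^{-i\omega t}w_j(\tau)$, with $\tau=\omega^2t$ and

$$\frac{dw_j}{d\tau}=-\frac i\pi\sum_{k\ne j}\Delta_{jk}(|w_j-w_k|)\,\frac{w_j-w_k}{|w_j-w_k|}.\tag{4}$$

Equation (4) describes point vortices of circulations $A_j$ and has no adjustable parameter. It is Hamiltonian:

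$$A_j\frac{dw_j}{d\tau}=-2i\frac{\partial H}{\partial\bar w_j},\qquad H=\sum_{j<k}\frac{A_j}{\pi}\int_0^{|w_j-w_k|}\Delta_{jk}(r)\,dr .\tag{5}$$

It conserves $H$, $\sum A_jw_j$ and $\sum A_j|w_j|^2$.

## III. Results

### A. From the wave equation to vortices

We write $\ell=\ln(1/\omega)$ and denote the $L^2$ norm by $\|\cdot\|$.

**Theorem 1.** *Fix $N$, amplitudes $A_j>0$ and numbers $\delta,R>0$. There are $c,C>0$ such that the following holds for all small enough $\omega$. Let $w$ solve Eq. (4) on $[0,T]$, with $T\le c\ell$, $|w_j|\le R$ and $|w_j-w_k|\ge\delta$. Assume that the numbers $\mathrm{Re}\,w_j(0)$ are at least $\delta$ apart. Let $\psi$ solve Eq. (1) with*

$$\psi(\cdot,0)=\sum_jS_{A_j,\ \mathrm{Im}\,w_j(0),\ \mathrm{Re}\,w_j(0)/\omega,\ \theta_j^0}+r_0 .$$

*The phases $\theta_j^0$ are arbitrary, and $r_0$ is a Schwartz function with $\|r_0\|\le\omega$ and $\|r_0'\|+\omega\|xr_0\|\le1$. Set $E(t)=C\omega\ell^6e^{C\omega^2t}$. Then there are functions $a_j,v_j,Y_j,\theta_j$ of $t$ such that, for $0\le t\le T/\omega^2$:*

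1. *$|a_j-A_j|+|\omega Y_j+iv_j-e^{-i\omega t}w_j(\omega^2t)|\le E(t)\le\omega^{1/2}$.*
2. *The $L^2$ norm of $\psi$ at distance more than $C\ell$ from all the $Y_j$ is at most $E(t)$.*
3. *Whenever the $Y_j$ are more than $C\ell$ apart, $\|\psi-\sum_jS_{a_j,v_j,Y_j,\theta_j}\|\le E(t)$.*

For $T=c\ell$, each pair collides about $c\ell/(\pi\omega)$ times. Any number of solitons may overlap at once, and the collision speeds may be any fixed positive numbers, however small.

The main difficulty is that radiation cannot leave the trap, so a stability constant lost at each collision would grow exponentially with their number. We instead follow the part of $\|\psi\|^2$ that is not accounted for by the local Zakharov-Shabat eigenvalues. This quantity is nonnegative, and collisions change it only through the weak curvature of the trap.

### B. Pairs and triplets

For $N=2$, the difference $w_1-w_2$ keeps its length $r$ and rotates at the rate $\Omega=(\Delta_{12}+\Delta_{21})/(\pi r)$. The relative frequency shift is $\omega\Omega$, the effect studied in Refs. [2,6]. If the amplitudes are equal and one soliton starts at rest at the center, the two exchange their oscillations after $1/(2\omega\Omega)$ trap periods. Such an exchange is seen in Ref. [3].

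Three solitons behave like three classical vortices [13].

**Theorem 2.** *For $N=3$, Eq. (4) is Liouville integrable. For equal amplitudes, in addition:*

1. *Initially distinct points remain a positive distance apart for all $\tau$. Theorem 1 thus applies to every initial configuration with distinct positions.*
2. *The only triangles that rotate rigidly are the equilateral ones, which are stable, and the equally spaced collinear ones, which are saddles. Every other shape varies periodically or connects two saddles.*
3. *The topological entropy vanishes on every compact invariant set.*

This suggests a reading of the two triplet experiments of Ref. [3]. The regular one starts from positions $(-q,0,q)$ and velocities $(-v/2,v,-v/2)$. These form an isosceles triangle, which is equilateral when $v=2\omega q/\sqrt3$. The irregular one starts without relative velocities and with the middle soliton slightly displaced, so it lies close to a saddle. Strong sensitivity to the initial positions is expected there even though the averaged motion is integrable. We offer this only as an interpretation, since the values quoted in Ref. [3] give $\omega\approx0.2$, which need not be in the range of Theorem 1.

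### C. Quadruplets and the onset of chaos

We now add a fourth identical soliton, far from a triplet in the position-velocity plane.

**Theorem 3.** *Let $N=4$, with equal amplitudes. Consider the saddle of a triplet with spacing $d$, and a fourth point at distance about $\rho$. For every small $d>0$, and for every $d>0$ outside a discrete set, the following holds when $\rho$ is large enough. Modulo translations and rotations, Eq. (4) has a hyperbolic periodic orbit near this saddle, with a homoclinic orbit that is transverse within its energy level. It therefore has a Smale horseshoe and positive topological entropy.*

The proof uses Melnikov's method, as has been done for classical vortices [14]. The interaction here is different, and the required integral is evaluated exactly in Eq. (S18).

The contrast between three and four solitons carries over to the wave equation. Fix a resolution and a compact set of data $w(0)$ whose orbits satisfy the hypotheses of Theorem 1. Call two solutions *distinguishable* if one of their points $z_j$ differs by more than this resolution at some time $t\le c\ell/\omega^2$. Let $\mathcal N(\omega)$ be the largest number of pairwise distinguishable solutions of Eq. (1), with all phases and all admissible $r_0$ allowed.

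**Corollary.** *For three identical solitons, $\mathcal N(\omega)=\omega^{-o(1)}$ for every compact set and every resolution. For four identical solitons, there are a compact set, a resolution and $\kappa>0$ such that $\mathcal N(\omega)\ge\omega^{-\kappa}$ for all small $\omega$.*

## IV. Conclusion

We have shown that solitons in a weak harmonic trap obey a point-vortex law over a diverging number of collisions. The law follows from the wave equation and remains valid through the multiple collisions that defeat the usual particle model. It is integrable for three solitons and has chaotic orbits for four.

The results are asymptotic, and their constants are not explicit. They do not exclude chaos of three solitons in tight traps, at finer resolution or at later times. Nor do they estimate the size of the chaotic region for four. A fiber loop could test them by following a triplet prepared near its saddle as the trap is weakened, with and without a fourth soliton of larger oscillation amplitude.

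## References

[1] V. E. Zakharov and A. B. Shabat, Sov. Phys. JETP **34**, 62 (1972).

[2] J. H. V. Nguyen, P. Dyke, D. Luo, B. A. Malomed and R. G. Hulet, Nat. Phys. **10**, 918 (2014).

[3] F. Copie, P. Suret and S. Randoux, arXiv:2506.13544.

[4] R. Scharf and A. R. Bishop, Phys. Rev. A **46**, R2973 (1992).

[5] A. D. Martin, C. S. Adams and S. A. Gardiner, Phys. Rev. Lett. **98**, 020402 (2007); Phys. Rev. A **77**, 013620 (2008).

[6] A. D. Martin, arXiv:1504.01787.

[7] J. Holmer and M. Zworski, arXiv:0709.0478.

[8] W. K. Abou Salem, J. Fröhlich and I. M. Sigal, Commun. Math. Phys. **291**, 151 (2009).

[9] J. Holmer, G. Perelman and M. Zworski, arXiv:0912.5122.

[10] T. Potter, arXiv:1009.4910.

[11] L. Guo, M. Liu and M. Marthaler, arXiv:1503.03096.

[12] D. Bagchi *et al.*, arXiv:2306.11713; see also X. Cao, V. B. Bulchandani and J. E. Moore, arXiv:1710.09330.

[13] H. Aref, Phys. Fluids **22**, 393 (1979).

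[14] S. L. Ziglin, Sov. Math. Dokl. **21**, 296 (1980); J. Koiller and S. P. Carvalho, Commun. Math. Phys. **120**, 643 (1989); M. S. A. C. Castilla, V. Moauro, P. Negrini and W. M. Oliva, Ann. Inst. H. Poincaré Phys. Théor. **59**, 99 (1993).

[15] Yu. S. Kivshar and B. A. Malomed, Rev. Mod. Phys. **61**, 763 (1989).

[16] T. Mizumachi and D. Pelinovsky, Int. Math. Res. Not. **2012**, 2034; H. Koch and D. Tataru, arXiv:2008.13352.

[17] B. Doyon, F. Hübner and T. Yoshimura, arXiv:2311.06369.

[18] R. Carles, Commun. Math. Sci. **9**, 937 (2011).

[19] A. Katok and B. Hasselblatt, *Introduction to the Modern Theory of Dynamical Systems* (Cambridge, 1995).

---

# Supplemental material

Sections I and II prove Theorem 1. Section III proves Theorems 2 and 3 and the Corollary. The variation formulas below belong to soliton perturbation theory [15]. Measuring radiation by removing solitons is the idea of Ref. [16], and a correction for the curvature of the potential appears in Ref. [7]. The shifted positions $y_j$ are analogous to the free coordinates of Ref. [17].

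Constants $c,C$ depend only on $N,A_j,\delta,R$, and $L$ is a large length.

## I. Local spectral data

### A. Parameters attached to an eigenvalue

For $u$ in a bounded subset of $L^2$, and $\lambda=(-v+ia)/2$ in a compact subset of the upper half-plane, consider

$$f'=\begin{pmatrix}-i\lambda&u\\-\bar u&i\lambda\end{pmatrix}f .\tag{S1}$$

The Jost solutions are $\varphi^\mp=e^{\mp i\lambda x}m^\mp$, with $m^-(-\infty)=(1,0)$ and $m^+(+\infty)=(0,1)$. They satisfy

$$m_1^-=1+\int_{-\infty}^xu\,m_2^-\,dy,\qquad m_2^-=-\int_{-\infty}^xe^{2i\lambda(x-y)}\bar u\,m_1^-\,dy,\tag{S2}$$

and similarly for $m^+$. Gronwall's inequality gives $|m_1^-|\le e^{\|u\|^2/a}$. Iterating Eq. (S2), with general initial data for the last item, gives the following facts.

- $m^\pm$ and $\alpha(\lambda)=\det(\varphi^-,\varphi^+)$ are bounded analytic functions of $(\lambda,u,\bar u)$.
- $m_1^--1$, $m_2^+-1$ and $\alpha-1$ are $O(\|u\|^2)$. The components $m_2^-$ and $m_1^+$ are $O(\|u\|)$ in $L^2\cap L^\infty$.
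- Every solution satisfies $|f(x)|\le Ce^{a|x-y|/2}|f(y)|$.

At a zero of $\alpha$ we have $f:=\varphi^-=b\varphi^+$. Define real numbers $Y,\theta$ and a complex number $X$ by

$$b=-e^{-2i\lambda Y-i\theta},\qquad X=\frac{\int xf_1f_2}{\int f_1f_2}.\tag{S3}$$

For $u=S_{a,v,Y,\theta}$ this returns the soliton's parameters, and $X=Y$. Translating $u$, or multiplying it by $e^{i(\beta_0+\beta_1x)}$, changes $(a,v,Y,\theta)$ exactly as it does for a soliton. We call the eigenvalue *regular* if $|\alpha'(\lambda)|\ge c$.

**Lemma 1.** *Near a regular eigenvalue, $a,v,Y,\theta,X$ are smooth functions of $u$ on an $L^2$ ball of radius $c$. Their first two derivatives, and $X-Y$, are bounded by $C$.*

*Suppose also that $u$ and $h$ are supported in an interval of length at most $CL$, and that $\operatorname{supp}h$ is at distance at least $L$ from $Y$. Let $U$ be the $L/2$-neighborhood of $\operatorname{supp}h$. Then*

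$$|D\lambda[h]|\le Ce^{-cL}\|h\|_{H^{-1}},\qquad |DY[h]|+|D\theta[h]|\le C\big(\|u\|_{L^2(U)}+e^{-cL}\big)\|h\|_{H^{-1}} .\tag{S4}$$

*Proof.* Translate so that $Y=0$. Then $|b|=1$, and the bounds on $m^\pm$ give $|f|\le Ce^{-a|x|/2}$. Since $\alpha'=-(2i/b)\int f_1f_2$, we have $|\int f_1f_2|\ge c$. The growth bound then gives $|f(0)|\ge c$.

By the implicit function theorem, $\lambda$ is analytic in $(u,\bar u)$ on a uniform ball. So is $b$, which is the ratio of a component of $m^-(0)$ to the same component of $m^+(0)$. So is $X$, by the exponential bound on $f$. Cauchy's estimates prove the first assertions.

Let $[x_-,x_+]$ be the supporting interval. The product $f_1f_2$ vanishes outside it, so $x_\pm=O(L)$. Choose a second solution $g$ with $\det(f,g)=1$ and $|g(0)|\le C$. Then $|f||g|\le C$ everywhere. Integrating the $x$-derivatives of $\det(\delta f,f)$ and $\det(\delta f,g)$ gives

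$$D\lambda[h]=\frac{\int(hf_2^2+\bar hf_1^2)}{2i\int f_1f_2},\tag{S5}$$

$$D\ln b[h]=\int(hf_2g_2+\bar hf_1g_1)-iD\lambda[h]\Big(x_-+x_++\int_{x_-}^{x_+}(f_1g_2+f_2g_1)\Big).$$

The functions $f_1^2$ and $f_2^2$ are exponentially small in $H^1$ near $\operatorname{supp}h$, which proves the bound on $D\lambda$. The last bracket is $O(L)$.

The product $p=f_1g_1$ is a bounded solution of $p'+2i\lambda p=u(f_1g_2+f_2g_1)$. Hence $|p|\le Ce^{-a|\cdot|}*|u|$, and its $H^1$ norm near $\operatorname{supp}h$ is at most $C(\|u\|_{L^2(U)}+e^{-cL})$. The same holds for $f_2g_2$. Finally, $D\ln b=-2i\lambda DY-iD\theta$ at $Y=0$. ∎

Since $(f_1f_2)'=uf_2^2-\bar uf_1^2$, Eq. (S5) also gives, for a smooth real function $V$,

$$D\lambda[-iVu]=\frac{\int V'f_1f_2}{2\int f_1f_2}.\tag{S6}$$

### B. Energy carried by radiation

For a compactly supported $u$ with distinct eigenvalues $\lambda_1,\dots,\lambda_n$, set $\mathcal M(u)=\|u\|^2-2\sum a_j$.

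**Lemma 2.** *We have $\mathcal M\ge0$ and*

$$\alpha(\lambda)=(1+O(\mathcal M))\prod_j\frac{\lambda-\lambda_j}{\lambda-\bar\lambda_j}.\tag{S7}$$

*If $\mathcal M$ is small and the eigenvalues are at least $\delta/8$ apart, they are regular, and:*

*(a) The $L^2$ norm of $u$ at distance at least $L/2$ from all the $Y_j$ is $O(\sqrt{\mathcal M}+e^{-cL})$.*

*(b) If $u$ is supported in an interval of length at most $CL$, then $|\sum\mathrm{Im}\,X_j|\le CL^2\sqrt{\mathcal M}$.*

*(c) If $n=1$, then $\|u-S_{a,v,Y,\theta}\|\le C\sqrt{\mathcal M}$.*

*Proof.* Let $f$ be the eigenfunction at $\lambda_1$. The Darboux matrix $\lambda-\bar\lambda_1-(\lambda_1-\bar\lambda_1)ff^*/|f|^2$ maps solutions for $u$ to solutions for

$$\tilde u=u+2a_1\frac{f_1\bar f_2}{|f|^2}.$$

This potential is again compactly supported, and its function $\alpha$ is that of $u$ multiplied by $(\lambda-\bar\lambda_1)/(\lambda-\lambda_1)$. Equation (S1) gives

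$$|\tilde u|^2-|u|^2=a_1\,\partial_x\frac{|f_1|^2-|f_2|^2}{|f|^2},$$

so $\|\tilde u\|^2=\|u\|^2-2a_1$. Removing all $n$ eigenvalues leaves a potential of squared norm $\mathcal M$. This proves nonnegativity, Eq. (S7) and regularity.

By Lemma 1, $\mathcal M$ is a nonnegative function with bounded second derivative on a uniform ball. Taylor's formula therefore gives

$$|D\mathcal M[h]|\le C\sqrt{\mathcal M}\,\|h\|,\qquad D\mathcal M[h]=2\,\mathrm{Re}\int\bar uh-4\sum_j\mathrm{Im}\,D\lambda_j[h].$$

For (a), take $h$ to be the restriction of $u$ to the distant region and use Eq. (S5). For (b), take $h=-\frac i2(x-x_0)^2u$ with $x_0$ in the support, and use Eq. (S6).

For (c), $g=(-\bar f_2,\bar f_1)/|f|^2$ solves Eq. (S1) for $\tilde u$, and $u=\tilde u+2a\,g_1\bar g_2/|g|^2$. Since $g$ grows at both ends, $g=c_-\tilde\varphi^-+c_+\tilde\varphi^+$ with $c_\pm\ne0$. Replacing $\tilde m^\mp$ by $(1,0)$ and $(0,1)$ turns $2a\,g_1\bar g_2/|g|^2$ into an exact soliton $S$. The pointwise error is

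$$O\big(\|\tilde u\|\,|S|+|\tilde m_2^-|+|\tilde m_1^+|\big),$$

so $\|u-S\|\le C\sqrt{\mathcal M}$. By Lemma 1, the parameters of $S$ are within $C\sqrt{\mathcal M}$ of those of $u$. ∎

### C. Separated groups of solitons

**Lemma 3.** *Let $u=\sum_iu_i$, where the $u_i$ are supported in intervals separated by gaps of at least $L$. Suppose that either $u$, or the family $(u_i)$, has $n$ uniformly separated eigenvalues and small total $\mathcal M$. Then so does the other, and the eigenvalues agree up to $O(e^{-cL})$. If $\lambda_j$ belongs to $u_i$, then*

$$Y_j(u)=Y_j(u_i)+\frac12\sum_{k\ \rm right}\Delta_{jk}-\frac12\sum_{k\ \rm left}\Delta_{jk}+O(\mathcal M+e^{-cL}).\tag{S8}$$

*The sums run over the eigenvalues of the pieces to the right and to the left of $u_i$. Here $\Delta_{jk}$ is evaluated at the amplitudes $a_j,a_k$ and at $r=|v_j-v_k|$.*

*Proof.* Across a gap, $m_1^-$ is constant and $m_2^-$ shrinks by a factor at most $e^{-aL}$. Thus, on the interval of $u_i$ and in the adjacent gaps, up to errors $O(e^{-cL})$,

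$$m^-(u)=m^-(u_i)\prod_{i'<i}\alpha(u_{i'}),\qquad m^+(u)=m^+(u_i)\prod_{i'>i}\alpha(u_{i'}).$$

In particular, $\alpha(u)=\prod_i\alpha(u_i)+O(e^{-cL})$, and Rouché's theorem matches the eigenvalues. The nonnegative numbers $\mathcal M(u_i)$ then add up to $\mathcal M(u)+O(e^{-cL})$.

Taking the ratio of the two Jost solutions shows that $b_j$ is multiplied by $\prod_{i'<i}\alpha(u_{i'})/\prod_{i'>i}\alpha(u_{i'})$. Equation (S8) follows from Eq. (S7), together with $|b_j|=e^{a_jY_j}$ and $|\lambda_j-\bar\lambda_k|^2/|\lambda_j-\lambda_k|^2=e^{a_j\Delta_{jk}}$. ∎

## II. Derivation of the vortex model from the GP equation

The solution of Eq. (1) is global, remains a Schwartz function, and conserves its norm and energy [18]. Both are bounded independently of $\omega$. The Gagliardo-Nirenberg inequality therefore gives $\|\psi\|_{H^1}+\|\psi\|_\infty\le C$ at all times.

Take $L=K\ell$, with $K$ so large that all the terms $e^{-cL}$ above, multiplied by the powers of $L$ that occur, are $O(\omega^5)$.

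### A. Windows

At each integer time, group the positions $Y_j$ into *clusters*, which are maximal chains with successive gaps at most $10L$. Give each cluster a smooth cutoff $0\le\chi\le1$. It equals one within $2L$ of the cluster's convex hull and vanishes beyond $2L+1$. These windows are disjoint and are kept fixed during the next unit of time.

The parameters of soliton $j$ are those of the corresponding eigenvalue of $u=\chi\psi$. Set

$$\mathcal M=\|\psi\|^2-2\sum_ja_j=\int\Big(1-\sum\chi^2\Big)|\psi|^2+\sum\mathcal M(\chi\psi),$$

$$\varepsilon=\sqrt{\mathcal M}+\omega^2,\qquad \beta=\varepsilon^2+\omega^2L^2 .$$

At $t=0$, each cluster is a single soliton, with parameters within $O(\omega)$ of the prescribed ones. Moreover $\mathcal M=O(\omega^2)$, because $\mathcal M(u)$ is smooth and has its minimum value, zero, at an exact soliton.

We argue by continuation, as long as

$$\varepsilon^2\le\omega,\qquad|a_j-A_j|\le A_j/2,\qquad|z_j|\le R+1,\qquad|z_j-z_k|\ge\delta/2 .\tag{S9}$$

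Two solitons in one cluster then have $|v_j-v_k|\ge\delta/3$, so Lemma 2 applies in every window. Equal eigenvalues in different windows cause no difficulty. By Lemma 2(a), the norm of $\psi$ at distance at least $L/2$ from all the $Y_j$ is $O(\varepsilon)$.

**Evolution in a fixed window.** We have

$$u_t=\tfrac i2u_{xx}+i|u|^2u-iVu+F,\qquad F=-i\chi'\psi_x-\tfrac i2\chi''\psi+i\chi(1-\chi^2)|\psi|^2\psi .$$

The term $F$ is supported at distance at least $L$ from all the $Y_j$, and $\|F\|_{H^{-1}}\le C\varepsilon$. We treat it with Eq. (S4). The NLS part leaves $\lambda$ fixed and gives $\partial_t\ln b=2i\lambda^2$ [1].

For the trap, we use Eq. (S6) and write

$$V=V(Y)+\omega^2Y(x-Y)+\tfrac12\omega^2(x-Y)^2 .$$

The first two terms act by the exact phase symmetries. The last one, multiplied by $u$, has norm $O(\omega^2L^2)$. For each soliton, we obtain

$$\begin{aligned}\dot a&=\omega^2\,\mathrm{Im}\,X+O(\omega^5),&\dot v&=-\omega^2\,\mathrm{Re}\,X+O(\omega^5),\\ \dot Y&=v+O(\beta),&\dot\theta&=\tfrac12(a^2+v^2)-V(Y)+O(\beta).\end{aligned}\tag{S10}$$

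**Change of windows.** Intersect the old clusters with the new ones. The resulting groups are at least $9L$ apart. Give them cutoffs $\chi_i$ with margin $3L/2$.

We pass from an old field $\chi\psi$ to $\sum_i\chi_i\psi$ along a straight line. The difference has norm $O(\varepsilon)$ and lies at distance at least $L$ from all the solitons. By Eq. (S4), the eigenvalues change by $O(\omega^5)$, while $Y_j$ and $\theta_j$ change by $O(\varepsilon^2)$. We then separate the groups with Lemma 3, and perform the same two operations in reverse to reach the new windows.

Let $\sigma_{jk}=\mathrm{sgn}(Y_j-Y_k)$ for solitons in different clusters, and $\sigma_{jk}=0$ otherwise. From now on, $\Delta_{jk}$ is evaluated at the current amplitudes and at $r=|z_j-z_k|$. When $\sigma_{jk}$ changes, this $r$ equals $|v_j-v_k|+O(\omega^2L^2)$. The jumps at a change of windows are therefore

$$[\lambda_j]=O(\omega^5),\qquad[Y_j]=\frac12\sum_k\Delta_{jk}[\sigma_{jk}]+O(\beta).\tag{S11}$$

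For a soliton that is alone in its cluster before and after the change, $[\theta_j]=O(\varepsilon^2)$.

### B. Time spent in collisions

A *step* is a unit time interval together with the change of windows at its end. It is *quiet* if all clusters are single solitons before and after that change, and *crowded* otherwise. Define

$$y_j=Y_j-\frac12\sum_k\Delta_{jk}\sigma_{jk}.$$

By Eqs. (S10) and (S11), in any step $y_j$ increases by $v_j+O(\omega)$, and $v_j$ changes by $O(\omega)$.

A crowded step involves a pair with $|y_j-y_k|\le CL$ and $|v_j-v_k|\ge\delta/3$. During the next $c/\omega$ steps, the relative velocity keeps its sign and stays above $\delta/4$ in modulus. The difference $y_j-y_k$ thus moves monotonically and leaves this strip after $O(L)$ steps. Consequently, **each trap period contains $O(L)$ crowded steps.**

### C. Growth of the radiation

Equation (S10) gives

$$\dot{\mathcal M}=-2\omega^2\sum_j\mathrm{Im}\,X_j+O(\omega^5).$$

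By Lemma 2(b), $\mathcal M$ changes by $O(\omega^2L^2\varepsilon)$ in a crowded step. In quiet steps, we show that $\mathrm{Im}\,X$ is a time derivative up to a small error.

For a soliton alone in its window, write

$$u=a\,e^{i[v(x-Y)+\theta]}(Q+r)(y),\qquad y=a(x-Y),\qquad Q=\mathrm{sech}\,y .$$

Lemma 2(c) gives $\|r\|\le C\varepsilon$, and hence $X-Y=O(\varepsilon)$. Also $\|r\|_\infty\le C$. Define

$$P(y)=\int_y^\infty sQ^2(s)\,ds,\qquad B(y)=\int_0^y\frac{P}{Q^2},\qquad W(y)=\int_0^yB .$$

The function $B$ is odd, and $WQ$ is a Schwartz function. We claim that

$$\mathrm{Im}\,X=-\frac1a\int\frac{(BQ^2)'}{Q}\,\mathrm{Im}\,r\,dy+O(\varepsilon^2).\tag{S12}$$

By the symmetries and Lemma 1, it suffices to compute the derivative of $\mathrm{Im}\,X$ at $u=Q$. Real perturbations keep $f$ and $X$ real, so they do not contribute. For imaginary ones, it suffices by density to take $u=Qe^{is\vartheta}$, with $\vartheta$ real, smooth and compactly supported.

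Put $f_2/f_1=-e^{\eta-is\vartheta}$ and $\nu=-2i\lambda-is\vartheta'$. Equation (S1) becomes

$$\eta'=-\nu+2Q\cosh\eta,\qquad(\ln f_1f_2)'=-2Q\sinh\eta .$$

At $s=0$ we have $\nu=1$, $\eta=y$ and $f_1f_2\propto Q^2$. Denoting $s$-derivatives at zero by a subscript $s$, we find

$$(Q^2\eta_s)'=-Q^2\nu_s,\qquad(\ln f_1f_2)_s'=-2\eta_s,$$

with $\eta_s$ bounded. Two integrations by parts give

$$X_s=\frac12\int yQ^2(\ln f_1f_2)_s=-\int P\eta_s=-\int BQ^2\nu_s=i\int BQ^2\vartheta' .$$

The constant part of $\nu_s$ drops out because $B$ is odd. This proves Eq. (S12).

Now substitute the representation of $u$ into its evolution equation, and use Eq. (S10) together with $\dot v+\omega^2Y=O(\omega^2)$. When tested against $WQ$, the result is

$$\partial_t\,\mathrm{Re}\,r=a^2L_-\,\mathrm{Im}\,r+O(\beta),\qquad L_-=-\tfrac12\partial_y^2+\tfrac12-Q^2 .$$

The nonlinear remainder is included in the error because it is bounded pointwise by $C|r|^2$. Since $L_-(WQ)=-(BQ^2)'/(2Q)$, the quantity

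$$\Phi=\frac2{a^3}\int WQ\,\mathrm{Re}\,r\,dy$$

satisfies $\Phi=O(\varepsilon)$ and $\dot\Phi=\mathrm{Im}\,X+O(\beta)$. Its jump at the end of a quiet step is $O(\beta)$. Hence $\mathcal M+2\omega^2\sum_j\Phi_j$ changes by $O(\omega^2\beta)$ in a quiet step.

Let $\varepsilon_*$ be the running supremum of $\varepsilon$. We sum over all steps. Each end of a run of quiet steps contributes $O(\omega^2\varepsilon_*)$, and there are $O(L(1+\omega t))$ crowded steps. With $\tau=\omega^2t$, this gives

$$\varepsilon_*^2\le C\omega^2+C\omega L^3(1+\tau)\,\varepsilon_*+C\int_0^\tau(\varepsilon_*^2+\omega^2L^2)\,d\tau' .$$

Young's and Gronwall's inequalities give the first bound below. The second follows from Eq. (S10), since $\mathrm{Im}\,X$ is $O(\varepsilon)$ in quiet steps and $O(1)$ in crowded ones:

$$\varepsilon\le C\omega L^3e^{C\tau},\qquad|a_j-A_j|\le C\omega L^3e^{C\tau}.\tag{S13}$$

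### D. Averaging

Let $\zeta_j=\omega y_j+iv_j=z_j+O(\omega)$. By Eqs. (S10) and (S11), over a step or any part of it, the increment of $\hat w_j=e^{i\omega t}\zeta_j$ is

$$-\frac{i\omega^2}2\sum_{k\ne j}\int\Delta_{jk}\,e^{i\omega t}\,\mathrm{sgn}\,\mathrm{Re}\big[e^{-i\omega t}(\hat w_j-\hat w_k)\big]\,dt\tag{S14}$$

plus an error. In a crowded step, this error is $O(\omega^2)$. In a quiet step it is $O(\omega\beta+\omega^2\varepsilon)$, because the sign then equals $\sigma_{jk}$, $X_j-Y_j=O(\varepsilon)$, and $\Delta_{jk}$ changes by $O(\omega^2)$.

Over one period, $\hat w$ changes by $O(\omega)$. Freezing it in Eq. (S14) alters the sign only on a set of times of measure $O(1)$. The average of $e^{is}\,\mathrm{sgn}\cos(s-\gamma)$ over $s$ is $(2/\pi)e^{i\gamma}$. If $\mathcal F$ denotes the right-hand side of Eq. (4), we obtain

$$\hat w(t+2\pi/\omega)-\hat w(t)=2\pi\omega\,\mathcal F(\hat w(t))+O\big(\omega^2L+\beta+\omega\varepsilon+\omega\max_j|a_j-A_j|\big).$$

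By Eq. (S13), the remainder is $O(\omega^2L^6e^{C\tau})$. This is an Euler scheme of step $2\pi\omega$ for Eq. (4), whose vector field is smooth near the orbit $w$. The discrete Gronwall inequality yields

$$|\hat w_j(t)-w_j(\omega^2t)|\le C\omega L^6e^{C\tau}.\tag{S15}$$

For $\tau\le c\ell$ with $c$ small, Eqs. (S13) and (S15) strictly improve Eq. (S9), so the argument continues up to $t=T/\omega^2$. They give assertion 1 of Theorem 1. Assertions 2 and 3 follow from Lemma 2(a,c) and $\|(1-\sum\chi)\psi\|^2\le\mathcal M$. ∎

## III. Regular and chaotic motion in the vortex model

For equal amplitudes, we rescale so that $A_j=1$. Then $H=\sum_{j<k}G(|w_j-w_k|)$, where $G(0)=0$ and

$$G'(r)=\frac1\pi\ln\Big(1+\frac4{r^2}\Big).$$

Both $G(r)$ and $G(\sqrt s)$ are increasing and strictly concave.

### A. Three solitons

For any amplitudes, $H$, $\sum A_j|w_j|^2$ and $|\sum A_jw_j|^2$ Poisson-commute, by the translation and rotation invariance of $H$. They are independent almost everywhere, which proves integrability.

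For equal amplitudes, let $\xi_j$ be the positions relative to the centroid, and let $I=\sum|\xi_j|^2$. At fixed $I$ and modulo rotations, the triangles form a sphere, on which the flow is Hamiltonian. Each hemisphere is parametrized by the squared side lengths $r_k^2$, which fill a disc in the plane $\sum r_k^2=3I$. The equator consists of the collinear configurations.

**No coincidences.** Write $3I=2\rho_0^2$. When two points coincide, $H=2G(\rho_0)$. Every other triangle has $H>2G(\rho_0)$, as two cases show.

- If the longest side satisfies $r_3\ge\rho_0$, then $G(r_1)+G(r_2)>G(r_3)\ge G(\rho_0)$, by strict subadditivity.
- Otherwise, concavity in $r^2$ gives $G(r_k)>(r_k^2/\rho_0^2)\,G(\rho_0)$ for each $k$.

Conservation of $H$ proves assertion 1, uniformly on compact sets of initial data.

**Critical points.** Strict concavity shows that the only critical point inside the disc is the equilateral maximum. On the equator, with $r_3=r_1+r_2$, a critical point requires $[G'(r_k)+G'(r_3)]/(r_k+r_3)$ to take the same value for $k=1,2$. This expression decreases strictly with $r_k$, so $r_1=r_2=d$.

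At this point, set $r_1-r_2=2e$ along the equator. Then $H$ changes by

$$\Big[G''(d)-\frac{G'(d)+G'(2d)}{3d}\Big]e^2+o(e^2),$$

which is negative. Across the equator, $H$ increases by a positive multiple of the squared area, because $G'(r)/r$ is larger at $d$ than at $2d$. The point is therefore a nondegenerate saddle.

The set where $H$ is at least the saddle value is convex in the disc, and it touches the equator only at the three saddles. Its boundary gives three orbits in each hemisphere that join the saddles cyclically. All other noncritical level curves are periodic orbits. This proves assertion 2.

Every ergodic invariant measure is thus carried by a circle or a torus with quasiperiodic motion. The variational principle [19] gives assertion 3. ∎

### B. Four solitons

Let $\xi_j$ and $I$ refer to the first three points, and let $H_3$ be their Hamiltonian. Let $D$ be the position of the fourth point relative to their centroid, and set $\mathcal Q=\sum_{j=1}^3\xi_j^2$.

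The quantity $I+\frac34|D|^2=:\frac34\rho^2$ is conserved. We reduce by rotations by taking $D$ real and positive, which leaves the standard symplectic form on the $\xi_j$. Since $\sum\xi_j=0$,

$$\sum_jG(|D-\xi_j|)=3G(D)-\frac{I+3\,\mathrm{Re}\,\mathcal Q}{\pi D^3}+O(D^{-4}),\qquad D=\rho-\frac{2I}{3\rho}+O(\rho^{-3}).$$

Up to a constant, the reduced Hamiltonian is analytic in $1/\rho$ and equals

$$H_3-\mu\,(3I+\mathrm{Re}\,\mathcal Q)+O(\mu^{4/3}),\qquad\mu=\frac3{\pi\rho^3}.\tag{S16}$$

It has two degrees of freedom and is invariant under cyclic relabeling of the triplet. Along its flow, $dI/d\tau=4\mu\,\mathrm{Im}\,\mathcal Q+O(\mu^{4/3})$.

**Splitting of the separatrix.** Fix the energy level of the saddles of spacing $d$. At $\mu=0$, they are three hyperbolic periodic orbits, rotating as $e^{-i\Omega\tau}$ with $\Omega>0$. They are joined by heteroclinic surfaces on which $I=2d^2$. Away from the periodic orbits, $I$ is a transverse coordinate to these surfaces within the energy level.

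The periodic orbits and their invariant manifolds persist and depend smoothly on $1/\rho$. The function $\tilde I=I-(2\mu/\Omega)\,\mathrm{Re}\,\mathcal Q$ satisfies

$$\frac{d\tilde I}{d\tau}=4\mu\,\mathrm{Im}\Big(\mathcal Q-\frac{i}{2\Omega}\frac{d\mathcal Q}{d\tau}\Big)+O(\mu^{4/3}).$$

The bracket vanishes on the unperturbed periodic orbits, and it decays exponentially along a heteroclinic orbit. By cyclic symmetry, $\tilde I$ takes the same value on the three perturbed periodic orbits, up to $O(\mu^{4/3})$.

Integrate from both ends, along the heteroclinic orbit rotated by an angle $\vartheta$. The gap in $I$ between the unstable and stable manifolds is

$$4\mu\,\mathrm{Im}(e^{2i\vartheta}\Gamma)+o(\mu),\qquad\Gamma=\int_{-\infty}^\infty\Big(\mathcal Q-\frac i{2\Omega}\frac{d\mathcal Q}{d\tau}\Big)d\tau .\tag{S17}$$

The error is small in $C^1$ as a function of $\vartheta$, by smooth dependence on $1/\rho$. If $\Gamma\ne0$, the gap has simple zeros, so the manifolds intersect transversally. Cyclic symmetry produces a transverse heteroclinic cycle, and the inclination lemma produces a transverse homoclinic orbit. By the Smale-Birkhoff theorem [19], an iterate of the return map then has a compact invariant set conjugate to the full shift on two symbols.

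It remains to show that $\Gamma\ne0$. Integration by parts shows that $\Gamma$ is the Abel limit $\lim_{k\to0^+}\int e^{-k|\tau|}\mathcal Q\,d\tau$.

**Evaluation for small $d$.** Measure lengths in units of $d$ and time in units of $d/G'(d)$. As $d\to0$, $G'(dr)/G'(d)\to1$ with all its derivatives on compact subsets of $r>0$. The limiting Hamiltonian is the perimeter $r_1+r_2+r_3$.

On its separatrix, $\sum r_k=4$ and $\sum r_k^2=6$. We can therefore write

$$r_k=\tfrac23\big[2+\cos(\phi+2\pi k/3)\big],\qquad0<\phi<2\pi/3 ,$$

and all sides stay at least $2/3$. Heron's formula for the area $\mathcal A$ gives

$$\mathcal A^2=\tfrac8{27}\sin^2\tfrac{3\phi}2,\qquad\Pi:=r_1r_2r_3=2-\tfrac12\mathcal A^2 .$$

Let $e_k$ be the complex side vectors, so that $\mathcal Q=\frac13\sum e_k^2$. The equations of motion give

$$\frac{dr_1^2}{d\tau}=\pm4\mathcal A\Big(\frac1{r_2}-\frac1{r_3}\Big),\qquad\frac{d\mathcal Q}{d\tau}=-2i\sum_k\frac{e_k^2}{r_k}.$$

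For $j\ne k$ we have $\mathrm{Re}(e_j^2\bar e_k^2)=r_j^2r_k^2-8\mathcal A^2$. It follows that $\mathrm{Re}(e_k^2\bar{\mathcal Q})=2r_k^2-\frac{16}3\mathcal A^2$. In the hemisphere where $\phi$ increases, and using $\sum_{j<k}r_jr_k=5$, we obtain

$$\frac{d\phi}{d\tau}=\frac{2\sqrt3\,\mathcal A}{\Pi},\qquad|\mathcal Q|^2=4-\frac{16}3\mathcal A^2,\qquad\frac{d\arg\mathcal Q}{d\tau}=-\frac2{|\mathcal Q|^2}\Big(8-\frac{80\mathcal A^2}{3\Pi}\Big).$$

The substitution $\cos(3\phi/2)=-\tanh s$ integrates these equations:

$$\frac{d\tau}{ds}=\frac1{\sqrt2}\Big(1-\frac2{27}\,\mathrm{sech}^2s\Big),\qquad\mathcal Q=\frac{14+8\sqrt2\,i\tanh s}{9}\,e^{-2\sqrt2\,is}.$$

In particular, the saddles remain hyperbolic in the limit.

Consider the Abel integrals of $1$, $\tanh s$, $\mathrm{sech}^2s$ and $\tanh s\,\mathrm{sech}^2s$ against $e^{-2\sqrt2is}$. They equal $\pi/\sinh(\sqrt2\pi)$ times $0$, $-i$, $2\sqrt2$ and $-4i$, respectively. The limiting value of $\Gamma$ is therefore

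$$\frac{\pi}{9\sqrt2\,\sinh(\sqrt2\pi)}\Big(8\sqrt2-\frac{56\sqrt2}{27}-\frac{64\sqrt2}{27}\Big)=\frac{32\pi}{81\sinh(\sqrt2\pi)}\ne0 .\tag{S18}$$

The integral in Eq. (S17) converges exponentially, uniformly near this limit. Hence $\Gamma\ne0$ for all small $d$.

For $d>0$, the saddles and their separatrices depend analytically on $d$. So does $\Gamma$, once we normalize $\mathcal Q$ to be positive at the isosceles midpoint of the orbit. Its zeros are therefore isolated. This proves Theorem 3. ∎

### C. Counting solutions of the wave equation

By Theorem 1, distinguishable solutions of Eq. (1) have vortex orbits that are separated by at least half the resolution at some $\tau\le c\ell$. For three identical solitons, zero entropy bounds their number by $e^{o(\ell)}=\omega^{-o(1)}$.

For four, the horseshoe lies in a compact set on which the points are distinct. For some $\tau_0>0$ and every $n$, it supplies $2^n$ orbits that separate, modulo rotations, by a fixed amount before time $n\tau_0$. Rotate each initial configuration so that its real parts are uniformly separated. Theorem 1 then applies to all of them with the same constants. Taking $n=\lfloor c\ell/\tau_0\rfloor$ gives at least $\omega^{-\kappa}$ distinguishable solutions of Eq. (1), for some $\kappa>0$. This proves the Corollary. ∎
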